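\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathsf D}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\car}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dive}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newtheorem{Corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}

\title[The Coulomb gas beyond the determinantal temperature]{Integration by parts, mixing and universality for the planar Coulomb gas beyond the determinantal temperature}
\author{Claude}
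\date{Autonomous unpublished manuscript}
\keywords{Coulomb gas, decay of correlations, Gibbs states, Ginibre process, integration by parts formula, quasi-invariance, universality.}

\begin{document}

\begin{abstract}
The planar Coulomb gas is determinantal at inverse temperature $\beta=2$, and it is known to be a fluid for $\beta\le2$. We prove that the fluid phase extends beyond this point. There is $\beta_0>2$ such that, for $2\le\beta\le\beta_0$, all tempered Gibbs states define the same point process. This process mixes exponentially, satisfies a Poincar\'e inequality, and is the local limit of the gas at every bulk point, for general confining potentials. For $\beta>2$, the Bochner--Kodaira formula for the gas has a negative singular term carried by the collisions. We control this term, uniformly in the number of particles, by a local exclusion principle.
\end{abstract}
\maketitle

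\section{Motivations}

Differential calculus for a point process starts with an integration by parts formula. Camilier and Decreusefond \cite{CD} derived one for determinantal processes from their quasi-invariance under diffeomorphisms. For uniformly log-concave measures, such a calculus yields variance bounds, decay of correlations and uniqueness in infinite volume. One would like the same conclusions for strongly repulsive processes, by arguments which survive the loss of determinantal formulas. The main test case is the planar Coulomb gas, or one-component plasma,
\begin{equation}\label{eq:gas}
d\mu_N(z)=\frac1{Z_N}\,|\D(z)|^\beta e^{-|z|^2}\,dz,\qquad \D(z)=\prod_{i<j}(z_i-z_j),\quad z\in\C^N .
\end{equation}
For $\beta=2$ it is determinantal and converges to the Ginibre process. Simulations indicate that it is a fluid up to $\beta\approx140$, see \cite{Lewin}.

For every $\beta$, the empirical field concentrates on the minimizers of a free energy \cite{LS}, and the local process has limit points \cite{AS}, which are stationary Gibbs states \cite{Leble}. Whether there is only one limit point, and only one Gibbs state, was asked in \cite{Leble}. Boursier and Lebl\'e \cite{BL} recently settled the case $\beta\le2$: correlations decay exponentially, the Gibbs state is unique among processes with controlled fluctuations, and the infinite-volume limit exists. In the same range, Berman \cite{Berman} had obtained sharp deviation inequalities from complex geometry. At $\beta=2$, Suzuki \cite{Suzuki} and Chafa\"\i\ \cite{Chafai} proved a Poincar\'e inequality uniform in $N$, by multiplying observables by $\D$ and applying H\"ormander's $\db$-estimate; see also \cite{Rosenzweig}.

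The value $2$ is a real threshold. After multiplication by $\D$, the remaining weight is $e^{-\varphi}$ with $\varphi=|z|^2+(2-\beta)\log|\D|$. This function is plurisubharmonic exactly when $\beta\le2$. For any larger $\beta$, its complex Hessian has a negative singular part on the collision set. On the physical side, the expansion of Jancovici \cite{Jancovici} suggests that the pair correlation stops being monotone at $\beta=2$.

We prove that the fluid phase nevertheless continues. There is $\beta_0>2$ such that, for $2\le\beta\le\beta_0$, all Gibbs states with bounded mean energy density define the same point process $\mathsf P_\beta$. It is the local limit of the gas at every bulk point, for a large class of $C^2$ potentials, without averaging or extraction. It satisfies a Poincar\'e inequality, and
\[
|\Cov(F,G)|\le 6e^{-L}\sqrt{\Var F\,\Var G}
\]
for all square integrable functionals $F$ and $G$ separated by an annulus of width $L$. This is Theorem \ref{thm:main}. We know of no earlier proof of these properties on an interval of values of $\beta$ above $2$. We do not compute $\beta_0$, and the value given by the proof is very close to $2$.

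The new step is Theorem \ref{thm:gap}, a lower bound for the $\db$-Laplacian on $(0,1)$-forms which is uniform in $N$. Each component of such a form describes one tagged particle among $N-1$ fermions, and the negative curvature is a contact attraction between the tagged particle and the others. Its strength is exactly critical, so an isolated collision can be removed by a change of unknown function. This leaves a potential $-C(\beta-2)r^{-2}$, where $r$ is the distance from the tagged particle to its \emph{second} neighbour. The exclusion principle controls this potential. We use it in the local form introduced by Dyson and Lenard \cite{DL} and developed for anyons in \cite{LuSo,LuSe}.

The rest adapts known ideas. The covariance formula is a complex version of that of Helffer and Sj\"ostrand \cite{HS}, and holomorphic functions are eliminated by rotation invariance as in \cite{Chafai,Suzuki}. The a priori estimates use subharmonicity in the manner of \cite{Ameur,Thoma}, and translation invariance is obtained as in \cite{FP,Leble}. Concentration estimates, which we use for uniqueness, also appear in \cite{BL}.

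Section \ref{sec:prelim} contains the definitions. In Section \ref{sec:ibp} we prove the spectral gap and deduce an integration by parts formula, concentration and mixing for $N$ particles. In Section \ref{sec:gibbs} we pass to infinite volume and prove the main theorem.

\section{Preliminaries}\label{sec:prelim}

\subsection{Point processes}
A configuration $\xi$ is a locally finite sum of Dirac masses on $\C$. Configurations carry the vague topology. We write $B(z,r)$ for an open disc and $dz$ for Lebesgue measure. A function is \emph{cylindrical} if
\[
F(\xi)=f\Big(\int h_1\,d\xi,\dots,\int h_k\,d\xi\Big),\qquad f\in C_b^\infty(\R^k),\quad h_i\in C_c^\infty(\C).
\]
We then set $|\nabla F|^2=\sum_{x\in\xi}|\nabla_xF|^2$. We say that $F$ is \emph{localized} in an open set $\Lambda$ if the $h_i$ are supported in $\Lambda$. For any point process, such functions are dense among the square integrable functions of the restriction of $\xi$ to $\Lambda$.

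Let $\mathcal S_N$ be the space of smooth symmetric functions $\C^N\to\C$ which are bounded and have bounded gradient. On configurations of $N$ points, cylindrical functions belong to $\mathcal S_N$.

\subsection{Coulomb gases and Gibbs states}
Throughout,
\[
\beta=2\alpha=2+2a,\qquad 0\le a\le 1/6,\qquad N\ge2 .
\]
We need two kinds of perturbations of \eqref{eq:gas}. The first is a tool.

\begin{hyp}\label{hyp:W}
The function $W:\C^N\to\R$ is smooth, symmetric and invariant under the rotations $z\mapsto e^{i\theta}z$. The difference $W-|z|^2$ is bounded and, for some $\lambda\ge1/2$,
\[
\lambda|u|^2\le\sum_{j,k}\partial_j\db_kW\,u_j\bar u_k\le2|u|^2,\qquad u\in\C^N .
\]
\end{hyp}
We denote by $\mu_W$ the probability measure proportional to $|\D|^\beta e^{-W}dz$. The second kind is the setting of universality.

\begin{hyp}\label{hyp:V}
The function $V:\C\to\R$ is $C^2$, with $\sup\Delta V<\infty$ and $\liminf_{|z|\to\infty}V(z)/\log|z|>\beta$. The point $x_0$ is interior to the support of the equilibrium measure, and $\Delta V(x_0)>0$.
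\end{hyp}
Recall from \cite[Theorem I.1.3]{ST} that the equilibrium measure $\sigma$ is a compactly supported probability measure with the following property. For a suitable constant, $\widehat V=\beta\log|\cdot|*\sigma+\mathrm{const}$ satisfies $\widehat V\le V$ almost everywhere, with equality almost everywhere on the support of $\sigma$. We magnify the gas $|\D|^\beta e^{-N\sum V(z_i)}$ around $x_0$ by the factor $b_N=(N\Delta V(x_0)/4)^{1/2}$. Its law becomes
\begin{equation}\label{eq:gasV}
\mu_N^V\propto|\D|^\beta e^{-\sum Q(z_i)}dz,\qquad Q(z)=NV(x_0+z/b_N).
\end{equation}
The Laplacian $\Delta Q$ is bounded above uniformly in $N$ and tends to $4$ locally uniformly. For $V=|z|^2$ and $x_0=0$ we recover $\mu_N$.

Since the interaction has long range, we describe an infinite system by its potential. Let $\mathcal U$ be the set of functions $U\in L^1_{loc}(\C)$, modulo constants, such that
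\[
\Delta U=2\pi\beta\,\xi-4
\]
for some configuration $\xi$. For a disc $B$ and a point $x\in\xi$, put
\[
U^B=U-\beta\sum_{y\in\xi\cap B}\log|\cdot-y|,\qquad U^x=U-\beta\log|\cdot-x| .
\]
Let $\mathcal F_B$ be the $\sigma$-algebra generated by $U^B$ and $\xi(B)$. It decreases as $B$ grows. We fix a smooth radial probability density $\eta$ supported in $B(0,1)$ and write $\overline U=\eta*U$.

\begin{Definition}\label{def:gibbs}
A random element of $\mathcal U$ is a Gibbs state if, for every disc $B$, conditionally on $\mathcal F_B$, the $n=\xi(B)$ points in $B$ have a density on $B^n$ proportional to $|\D(z)|^\beta\prod_ie^{U^B(z_i)}$. It is tempered if
\[
\sup_{z\in\C}\E|\nabla\overline U(z)|^2<\infty .
\]
\end{Definition}
Stationarity is not assumed. Testing $\Delta\overline U$ against a bump function shows that a tempered state satisfies $\sup_z\E\,\xi(B(z,s))^2<\infty$ for each $s$.

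For the finite gas \eqref{eq:gasV} we put $U=\beta\sum_i\log|\cdot-z_i|-Q$, and the conditional laws have the same form. In both cases, exchanging two variables of integration gives, for $G\ge0$,
\begin{equation}\label{eq:exchange}
\E\sum_{x\in\xi}\int G(x,y)\,e^{U^x(y)-U^x(x)}\,dy=\E\sum_{y\in\xi}\int G(x,y)\,dx .
\end{equation}

\subsection{The $\db$ operator}
Let $0<\eps\le1/N$. Choose a smooth function $g$ on $\R$, constant near $-\infty$, with $g(t)=t$ for $t\ge-1/\eps$ and $0\le g''\le\eps$. The function $\ell(z)=g(\log|z|^2)$ is smooth and radial, and we also regard it as a function of $|z|$. It satisfies
\begin{equation}\label{eq:ell}
\log|z|^2\le\ell\le\log_+|z|^2,\qquad 0\le\ell'\le\frac2{|z|},\qquad 0\le h:=\partial\db\ell\le\frac{\eps}{|z|^2}.
\end{equation}
The last bound is the reason for spreading the regularization over many scales. For $W$ satisfying Hypothesis \ref{hyp:W}, set
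\[
\varphi=W-a\sum_{i<j}\ell(z_i-z_j)+\mathrm{const},
\]
where the constant makes $\mu^\eps=|\D|^2e^{-\varphi}dz$ a probability measure. By dominated convergence, $\mu^\eps\to\mu_W$ in total variation as $\eps\to0$, and $\mu^\eps\ge(1-o(1))\mu_W$.

The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(e^{-\varphi})$. For $(0,1)$-forms $v=\sum v_j\,d\bar z_j$ in the domains of both $\db$ and its adjoint $\db^*$, let
\[
q(v,v')=\langle\db v,\db v'\rangle+\langle\db^*v,\db^*v'\rangle,\qquad q(v)=q(v,v).
\]

\begin{Theorem}[See \protect{\cite[Chapter IV]{Hormander}, \cite[Chapter VIII]{Demailly}}]\label{thm:BK}
The form $q$ is closed, the smooth compactly supported forms are a core, and
\begin{equation}\label{eq:BK}
q(v)=\sum_{j,k}\|\db_kv_j\|^2+\int\sum_{j,k}\partial_j\db_k\varphi\;v_j\bar v_k\,e^{-\varphi}.
\end{equation}
For a compactly supported Lipschitz function $f$,
\begin{equation}\label{eq:BK1}
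\|\partial_jf-f\partial_j\varphi\|^2=\|\db_jf\|^2+\int\partial_j\db_j\varphi\,|f|^2e^{-\varphi}.
\end{equation}
\end{Theorem}
For fixed $\eps$ the complex Hessian of $\varphi$ is bounded. Hence \eqref{eq:BK} holds on the whole domain, and this domain is stable under multiplication of the components by bounded Lipschitz functions.

A form is \emph{odd} if its pull-back by any permutation of the coordinates is the form multiplied by the signature. Each component $v_i$ is then antisymmetric in the variables other than $z_i$. For $F\in\mathcal S_N$, the form $\db(\D F)=\D\,\db F$ is odd.

\section{Integration by parts formula}\label{sec:ibp}

In this section $c$ and $C$ denote positive absolute constants. They never depend on $N$, $\eps$, $a$ or $W$.

\subsection{An isolated collision}

\begin{Lemma}\label{lem:collision}
Let $w$ be real and smooth on the closure of $B(0,R)$, with $|\partial\db w|\le3R^{-2}$. On this disc, put $d\nu=e^{a\ell-w}dz$ and $J=e^{a(\ell-\ell(R))}$. Let $u$ be smooth on the closed disc and $f=Ju$. If $a$ is smaller than an absolute constant, then
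\begin{align}
\int\big(|\db u|^2-ah|u|^2\big)\,d\nu&\ge\frac12\int J^{-2}|\db f|^2\,d\nu-\frac{Ca}{R^2}\int|u|^2\,d\nu,\label{eq:col1}\\
\frac1{R^2}\int|u|^2\,d\nu&\le C\int J^{-2}|\db f|^2\,d\nu+\frac C{R^2}\int|f|^2\,d\nu.\label{eq:col2}
\end{align}
\end{Lemma}

\begin{proof}
We use only the last two bounds in \eqref{eq:ell}, which are scale invariant. We may therefore take $R=1$ and $\ell(1)=0$. Write $w=w_0+2\Re H$, where $w_0$ is the logarithmic potential of $\car_{B(0,1)}\Delta w$ and $H$ is holomorphic. Replacing $u$ by $ue^{-H}$, we may assume that $|w|+|\nabla w|\le C$.

Let $(r,\theta)$ be polar coordinates and $\omega=e^{-a\ell}$. Then $u=\omega f$, $1\le\omega\le r^{-1/2}$ and $|\omega'|\le2a\omega/r$. Put
\[
I=\int\big(|\db f|^2+|f|^2\big)\,\omega .
\]
Take $\zeta\in C_c^\infty(B(0,1))$ with values in $[0,1]$, equal to $1$ on $B(0,1/2)$. Let $\phi=\zeta fe^{-w/2}$ and $M(r)=\int_0^{2\pi}\Im(\bar\phi\,\partial_\theta\phi)\,d\theta$. By Parseval's identity, $|M|\le\int_0^{2\pi}|\partial_\theta\phi|^2d\theta$. Hence
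\begin{equation}\label{eq:M}
\int_0^1|M\omega'|\,dr\le2a\int|\nabla\phi|^2\omega .
\end{equation}
Since $2\db=e^{i\theta}(\partial_r+ir^{-1}\partial_\theta)$, an integration by parts gives
\[
4\int|\db\phi|^2\omega=\int|\nabla\phi|^2\omega+\int_0^1M\omega'\,dr .
\]
It follows that $\int|\nabla\phi|^2\omega\le CI$. The Sobolev and H\"older inequalities give $\int|\phi|^2r^{-3/2}\le C\int|\nabla\phi|^2$, and therefore
\begin{equation}\label{eq:sob}
\int|f|^2|\omega'|\le CaI .
\end{equation}

Now let $\mathcal R=(|\db u|^2-ah|u|^2)\omega^{-1}-|\db f|^2\omega$. We have $\partial\db\omega=|\partial\omega|^2/\omega-ah\omega$, so
\[
\mathcal R=2\Re(\bar f\,\db f\,\partial\omega)+|f|^2\partial\db\omega
=\frac14\dive\big(|f|^2\nabla\omega\big)-\frac{\omega'}{2r}\Im(\bar f\,\partial_\theta f).
\]
This identity depends on the coefficient of $h$ being exactly $a$. The second expression, together with \eqref{eq:M} and \eqref{eq:sob}, gives $|\int\zeta^2e^{-w}\mathcal R|\le CaI$. The first gives $|\mathcal R|\le Ca(|\db f|^2+|f|^2)$ for $r\ge1/2$. Thus $|\int e^{-w}\mathcal R|\le CaI$, which is \eqref{eq:col1} for small $a$.

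Finally, $\int|\zeta f|^2r^{-1/2}\le C\int|\nabla(\zeta f)|^2=4C\int|\db(\zeta f)|^2$. Hence
\[
\int|f|^2\omega\le C\int|\db f|^2+C\int_{r>1/2}|f|^2,
\]
and \eqref{eq:col2} follows.
\end{proof}

\subsection{The exclusion principle}
In this part $z_1$ is fixed, and $f$ is a compactly supported Lipschitz function which is antisymmetric in $z_2,\dots,z_N$. Put
\[
\psi=fe^{-\varphi/2},\qquad k_j=\big(|\db_jf|+|\partial_jf-f\partial_j\varphi|\big)^2e^{-\varphi}.
\]
If $\partial_e$ is the real derivative in the direction $e=(e_j)_{j\ge2}$, then
\begin{equation}\label{eq:cov}
\Big|\partial_e\psi-i\Im\Big(\sum_je_j\partial_j\varphi\Big)\psi\Big|\le\sum_j|e_j|\sqrt{k_j}.
\end{equation}
In particular $\big|\nabla_j|\psi|\big|^2\le k_j$.

\begin{Lemma}\label{lem:local}
Let $\Lambda$ be a square of side $s\le1$. Let $n\ge2$ of the particles $z_2,\dots,z_N$ range over $\Lambda$, and freeze the others outside $\Lambda$. The position of $z_1$ is arbitrary. Then, summing over the moving particles,
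\begin{equation}\label{eq:local}
\int_{\Lambda^n}\sum_jk_j\ge\frac{c\,(n-1)}{s^2}\int_{\Lambda^n}|\psi|^2 .
\end{equation}
For $n=2$, the same holds when $\Lambda$ is a disc of radius $s\le1$.
\end{Lemma}

\begin{proof}
We first exchange two particles. Let $z_i=y+t$ and $z_j=y-t$, with $t=\rho e^{i\theta}$ and $\rho\le1/4$. Assume that all other particles, including $z_1$, are at distance at least $2\rho$ from $y$. As functions of $t$, $\psi$ is odd and $\varphi$ is even. By \eqref{eq:cov},
\[
|\partial_\theta\psi-iA\psi|^2\le2\rho^2(k_i+k_j),\qquad A=\tfrac12\rho\,\partial_\rho\varphi .
\]
The mean of $A$ over $\theta$ is $\bar A=\pi^{-1}\int_{|t|<\rho}\partial_t\db_t\varphi$. By Hypothesis \ref{hyp:W} and \eqref{eq:ell},
\[
-\tfrac12\le-a-2aN\eps\le\bar A\le4\rho^2\le\tfrac12 .
\]
The function $\psi\exp(-i\int_0^\theta(A-\bar A))$ has only odd Fourier modes. Consequently
\begin{equation}\label{eq:swap}
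\int_0^{2\pi}|\psi|^2\,d\theta\le8\rho^2\int_0^{2\pi}(k_i+k_j)\,d\theta .
\end{equation}

Next, choose a disc $B=B(y_0,s/8)\subset\Lambda$ which does not contain $z_1$, and two moving particles $z_i,z_j$. Let $O\subset\Lambda^n$ be the set where $|y-y_0|<s/32$, $|t|<s/32$, and the other moving particles are outside $B$. Inequality \eqref{eq:swap} gives $\int_O|\psi|^2\le s^2\int_O\sum_jk_j$. The relative volume of $O$ is bounded below in terms of $n$. The Poincar\'e inequality on $\Lambda^n$, applied to $|\psi|$, then gives
\[
\int_{\Lambda^n}|\psi|^2\le C_n\Big(s^2\int_{\Lambda^n}\big|\nabla|\psi|\big|^2+\int_O|\psi|^2\Big)\le2C_ns^2\int_{\Lambda^n}\sum_jk_j ,
\]
where $C_n$ depends only on $n$. This proves the lemma for $n\le4$.

For larger $n$ we use the subdivision argument of \cite{LuSe}. Let $e_n$ be the best constant in place of $c(n-1)$ in \eqref{eq:local}, over all squares of side at most $1$, all frozen positions and all $f$. Put $e_0=e_1=0$. We have just seen that $e_n>0$ for $n\ge2$. Cut $\Lambda$ into four equal squares, and split $\Lambda^n$ according to the square containing each particle. This gives
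\[
e_n\ge4\min_{n_1+\dots+n_4=n}(e_{n_1}+\dots+e_{n_4}).
\]
If $e_m\ge c(m-1)$ for all $m<n$, then $e_n\ge\min(4e_n,4c(n-4))$. Since $e_n>0$, we get $e_n\ge4c(n-4)$, which is at least $c(n-1)$ for $n\ge5$.
\end{proof}

Let $r_1\le r_2$ be the two smallest of the distances $|z_j-z_1|$, $j\ge2$. Put $r=\min(r_2,1)$, with $r=1$ if $N=2$.

\begin{Lemma}\label{lem:hardy}
With integrals taken over $z_2,\dots,z_N$,
\[
\int r^{-2}|f|^2e^{-\varphi}\le C\int\Big(\sum_{j\ge2}|\db_jf|^2+|f|^2\Big)e^{-\varphi}.
\]
\end{Lemma}

\begin{proof}
Denote by $I$ the integral on the right. Let $\chi_j=e^{-|z_j-z_1|}$ and
\[
K=\int\sum_{j\ge2}\chi_j^2k_j,\qquad P=\int\sum_{j\ge2}\chi_j^2|\psi|^2 .
\]
Since $\partial_j\db_j\varphi\le2$, formula \eqref{eq:BK1} applied to each $\chi_jf$ gives $K\le C(I+P)$.

Tile the plane by squares $\Lambda$ of side $s\le1$. Let $n_\Lambda$ be the number of particles $z_j$, $j\ge2$, in $\Lambda$, and let $\chi_\Lambda$ be the minimum of $e^{-|\cdot-z_1|}$ on $\Lambda$. Then
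\[
\sum_j\chi_j^2\le C\sum_\Lambda\chi_\Lambda^2(n_\Lambda-1)_++Cs^{-2}.
\]
Lemma \ref{lem:local} yields $P\le Cs^2K+Cs^{-2}I$. Choosing for $s$ a small absolute constant, we obtain $K\le CI$.

Now fix two indices $i,j\ge2$ and the positions of the other particles. Let $s=\min(1,\min_{l\ne1,i,j}|z_l-z_1|)$ and $\Lambda=B(z_1,s)$. For $(z_i,z_j)\in\Lambda^2$ we have $r=\max(|z_i-z_1|,|z_j-z_1|)$. Hardy's inequality in dimension four and Lemma \ref{lem:local} give
\[
\int_{\Lambda^2}r^{-2}|\psi|^2\le C\int_{\Lambda^2}\Big(\big|\nabla|\psi|\big|^2+s^{-2}|\psi|^2\Big)\le C\int_{\Lambda^2}(k_i+k_j).
\]
As the pair $\{i,j\}$ varies, these regions partition $\{r<1\}$ up to a null set. Hence $\int_{r<1}r^{-2}|\psi|^2\le CK\le CI$. On the complement $r=1$, and the lemma follows.
\end{proof}

\subsection{The spectral gap}

\begin{Theorem}\label{thm:gap}
There are absolute constants $a_0>0$ and $C_0$, with $C_0a_0\le1/4$, such that the following holds. Assume Hypothesis \ref{hyp:W} and $a\le a_0$. Then every odd form $v$ in the domain of $q$ satisfies
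\[
q(v)\ge(\lambda-C_0a)\|v\|^2\ge\tfrac14\|v\|^2 .
\]
\end{Theorem}

\begin{proof}
By Theorem \ref{thm:BK} and antisymmetrization, we may assume $v$ smooth and compactly supported. Write $h_{ij}=h(z_i-z_j)$. The curvature term in \eqref{eq:BK} is at least
\[
\lambda|v|^2-a\sum_{i<j}h_{ij}|v_i-v_j|^2\ge\sum_i\Big(\lambda-2a\sum_{j\ne i}h_{ij}\Big)|v_i|^2 .
\]
By symmetry, it suffices to show that $S_1+S_2\ge-Ca\|u\|^2$ for $u=v_1$, where
\begin{align*}
S_1&=\int\Big(|\db_1u|^2-a\sum_{j\ge2}h_{1j}|u|^2\Big)e^{-\varphi},\\
S_2&=\sum_{j\ge2}\int\big(|\db_ju|^2-ah_{1j}|u|^2\big)e^{-\varphi}.
\end{align*}
Each partner in a collision thus carries half of the attraction, which is the amount that Lemma \ref{lem:collision} allows. Put $X=\int r^{-2}|u|^2e^{-\varphi}$. It is finite, since $r$ vanishes only in real codimension four.

\emph{The tagged particle.} Fix distinct $z_2,\dots,z_N$ and let
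\[
R_j=\tfrac14\min\Big(1,\min_{l\ne1,j}|z_l-z_j|\Big).
\]
The discs $B(z_j,R_j)$ are disjoint, and $r\le|z_1-z_j|+4R_j$. For $z_1\in B(z_j,R_j)$, write $\varphi=w-a\ell(z_1-z_j)$. Then
\[
|\partial_1\db_1w|\le2+aN\eps R_j^{-2}\le3R_j^{-2},
\]
so \eqref{eq:col1} applies in the variable $z_1$. On this disc $R_j^{-2}\le25r^{-2}$, and outside it $h_{1j}\le25\eps r^{-2}$. Summing over $j$ and using $N\eps\le1$, we find
\begin{equation}\label{eq:S1}
S_1\ge-CaX .
\end{equation}

\emph{The other particles.} Let
\[
R_j'=\tfrac12\min\Big(1,\min_{l\ne1,j}|z_l-z_1|\Big),\qquad\Omega_j=\{|z_j-z_1|<R_j'\}.
\]
The sets $\Omega_j$ are disjoint, and $R_j'$ does not depend on $z_j$. On $\Omega_j$ we have $R_j'=r/2$. Outside $\Omega_j$ we have $|z_j-z_1|\ge r/2$, so $h_{1j}\le4\eps r^{-2}$. Define
\[
J=\min\big(1,e^{a(\ell(r_1)-\ell(r/2))}\big),\quad f=Ju,\quad\mathcal E=\sum_{j\ge2}\int J^{-2}|\db_jf|^2e^{-\varphi}.
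\]
The function $f$ is Lipschitz and antisymmetric in $z_2,\dots,z_N$.

On $\Omega_j$, Lemma \ref{lem:collision} applies in the variable $z_j\in B(z_1,R_j')$, with this same $J$. Its hypothesis holds as above, because the remaining particles are at distance at least $R_j'$ from the disc. Outside $\Omega_j$, we use
\[
|\db_ju|^2\ge\tfrac12J^{-2}|\db_jf|^2-|\db_j\log J|^2|u|^2 .
\]
There, almost everywhere, $\db_j\log J$ vanishes unless $z_j$ is the second neighbour of $z_1$, in which case its modulus is at most $a/r$. Summing over $j$ gives
\begin{equation}\label{eq:S2}
S_2\ge\tfrac12\mathcal E-CaX .
\end{equation}

\emph{Conclusion.} Outside $\bigcup_j\Omega_j$ we have $u=f$. We apply \eqref{eq:col2} on each $\Omega_j$, then Lemma \ref{lem:hardy} and the bound $J\le1$:
\[
X\le C\mathcal E+C\int r^{-2}|f|^2e^{-\varphi}\le C\big(\mathcal E+\|u\|^2\big).
\]
With \eqref{eq:S1} and \eqref{eq:S2}, this gives $S_1+S_2\ge(\frac12-Ca)\mathcal E-Ca\|u\|^2$. The first term is nonnegative for small $a$.
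\end{proof}

From now on, $\beta_0=2+2a_0$ and $2\le\beta\le\beta_0$. Let $\E^\eps$ be the expectation under $\mu^\eps$, and let $\Pi$ be the orthogonal projection of $L^2(\mu^\eps)$ onto the symmetric entire functions.

\begin{Theorem}\label{thm:ibp}
Assume Hypothesis \ref{hyp:W} and let $F\in\mathcal S_N$. There is a unique odd form $v$ such that
\begin{equation}\label{eq:defv}
q(v,v')=\langle\D\,\db F,v'\rangle
\end{equation}
for all odd $v'$ in the domain of $q$. For every $G\in\mathcal S_N$,
\begin{equation}\label{eq:ibp}
\E^\eps\big[(F-\Pi F)\,\overline G\big]=\langle v,\D\,\db G\rangle .
\end{equation}
Moreover,
\begin{equation}\label{eq:dbargap}
q(v)=\E^\eps|F-\Pi F|^2\le\frac1{\lambda-C_0a}\,\E^\eps|\db F|^2 .
\end{equation}
\end{Theorem}

\begin{proof}
Existence and uniqueness follow from Theorem \ref{thm:gap}, and so does the upper bound on $q(v)$. Let $v''$ be the component of $v$ orthogonal to $\ker\db$. It is odd, $\db^*v''=0$ and $\db v''=\db v$. Taking $v'=v''$ in \eqref{eq:defv} gives $\db v=0$.

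Then \eqref{eq:defv} says that the antisymmetric function $\D F-\db^*v$ is orthogonal to $\db^*v'$ for all odd test forms, hence for all test forms. This function is therefore entire. Being antisymmetric, it is $\D$ times a symmetric entire function. Since $\db^*v$ is orthogonal to the entire functions, $\db^*v=\D(F-\Pi F)$. Both identities follow.
\end{proof}

\begin{Remark}
Take $W=|z|^2$ and let $\eps\to0$ in \eqref{eq:dbargap}. Under $\mu_N$, the form $\E|\db F|^2$ on symmetric functions has a gap at least $1-C_0a$ above the entire functions, for all $N$. In physical terms, this is the gap above the lowest Landau level for $N$ anyons with statistics parameter $\alpha$. For $N=2$, the trial function $\bar t^{\,2}|t|^{-2\alpha}$, $t=z_1-z_2$, shows that the gap is at most $1-a$. The linear loss is therefore necessary, and this particular gap closes as $\beta$ increases to $4$.
\end{Remark}

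\subsection{Concentration and decay of correlations}
Write $F=\sum_{m\in\mathbb Z}F_m$, where $F_m(e^{i\theta}z)=e^{im\theta}F_m(z)$. This decomposition is orthogonal and commutes with $\Pi$. An entire function has no component with $m<0$, and its component with $m=0$ is constant. Thus
\begin{equation}\label{eq:rot}
\Pi F_m=0\quad(m<0),\qquad\Pi F_0=\E^\eps F .
\end{equation}

\begin{Corollary}\label{cor:conc}
Under Hypothesis \ref{hyp:W}, every real $F\in\mathcal S_N$ satisfies
\begin{equation}\label{eq:poincare}
\Var_{\mu_W}F\le2\,\E_{\mu_W}|\nabla F|^2 .
\end{equation}
Let $A\in\mathcal S_N$ be real and rotation invariant, with $|\nabla A|^2\le KR^2$ and with Hessian bounded by $K$ in operator norm. Then, for $0<\delta\le2$,
\begin{equation}\label{eq:conc}
\mu_N\big(|A-\E_{\mu_N}A|\ge\delta R^2\big)\le2e^{-\delta^2R^2/(4K)}.
\end{equation}
\end{Corollary}

\begin{proof}
For real $F$ we have $F_{-m}=\overline{F_m}$ and $|\db F|^2=|\nabla F|^2/4$. By \eqref{eq:rot} and \eqref{eq:dbargap},
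\[
\Var_{\mu^\eps}F\le2\E^\eps|F-\Pi F|^2\le2\E^\eps|\nabla F|^2 .
\]
Letting $\eps\to0$ gives \eqref{eq:poincare}.

For $|t|\le1/K$, the function $W=|z|^2-tA$ satisfies Hypothesis \ref{hyp:W}. By \eqref{eq:poincare}, the second derivative of $t\mapsto\log\E_{\mu_N}e^{tA}$ is at most $2KR^2$ on this interval. Markov's inequality with $t=\pm\delta/(2K)$ gives \eqref{eq:conc}.
\end{proof}

\begin{Theorem}\label{thm:mixing}
Let $F$ and $G$ be cylindrical functions localized in $B(0,R)$ and $\{|z|>R+L\}$ respectively. Under $\mu_N$,
\[
|\Cov(F,G)|\le6e^{-L}\sqrt{\Var F\,\Var G}.
\]
\end{Theorem}

\begin{proof}
We may assume $L\ge1$. We work under $\mu^\eps$ with $W=|z|^2$. We use only that $F,G\in\mathcal S_N$, that $\nabla_jF=0$ for $|z_j|\ge R$, and that $\nabla_jG=0$ for $|z_j|\le R+L$. Let $v$ be the form associated with $F$ by Theorem \ref{thm:ibp}. Define a measure on $\C$ by
\[
\mathfrak m(\Lambda)=\sum_j\int\car_\Lambda(z_j)|v_j|^2e^{-\varphi}.
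\]
Its total mass is $\|v\|^2\le4q(v)\le4\E^\eps|F|^2$.

For a real bounded Lipschitz function $\chi$ on $\C$, let $\chi v$ be the odd form with components $\chi(z_j)v_j$. Expanding \eqref{eq:BK}, we find
\begin{multline*}
q(\chi v)-\Re q(v,\chi^2v)\\
=\frac14\int|\nabla\chi|^2d\mathfrak m-a\sum_{i<j}\int h_{ij}\big(\chi(z_i)-\chi(z_j)\big)^2\Re(v_i\bar v_j)\,e^{-\varphi}.
\end{multline*}
By \eqref{eq:ell}, the last term is at most $N\eps\|\nabla\chi\|_\infty^2\|v\|^2$ in modulus. If $\chi=0$ on $B(0,R)$, then $q(v,\chi^2v)=0$ by \eqref{eq:defv}. For such $\chi$, Theorem \ref{thm:gap} gives
\begin{equation}\label{eq:agmon}
\int\chi^2d\mathfrak m\le4q(\chi v)\le\int|\nabla\chi|^2d\mathfrak m+o(1)\,\mathfrak m(\C),
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $F$.

Let $t=(|z|-R)_+$. The choice $\chi=\sinh\min(t,L-1)$ yields
\[
\cosh^2(L-1)\;\mathfrak m(t\ge L-1)\le(1+o(1))\,\mathfrak m(\C).
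\]
Next take $\chi=\min(1,(t-L+1)_+)$. Then \eqref{eq:agmon} gives
\[
q(\chi v)\le\frac{1+o(1)}{\cosh^2(L-1)}\,\E^\eps|F|^2 .
\]
Since $\chi(z_j)=1$ wherever $\db_jG\ne0$, formula \eqref{eq:ibp} becomes
\[
\big|\E^\eps[(F-\Pi F)\overline G]\big|=\big|\langle\db^*(\chi v),\D G\rangle\big|
\le\frac{1+o(1)}{\cosh(L-1)}\big(\E^\eps|F|^2\,\E^\eps|G|^2\big)^{1/2}.
\]
Now center $F$ and $G$. Apply this bound to $(F_m,G_m)$ for $m\le0$, and to their complex conjugates for $m>0$. In each case the projection vanishes, by \eqref{eq:rot}. We sum over $m$ with the Cauchy--Schwarz inequality, let $\eps\to0$, and use $1/\cosh(L-1)\le6e^{-L}$.
\end{proof}

\section{Quasi-invariance and Gibbs states}\label{sec:gibbs}

Constants may now depend on $V$ and $x_0$, on the Gibbs state and on the test functions.

\subsection{Limit points}

\begin{Lemma}\label{lem:tight}
Assume Hypothesis \ref{hyp:V}. Under $\mu_N^V$, the potentials $U$ are tight in $L^1_{loc}$ modulo constants. Every limit point is a tempered Gibbs state, and the configurations converge along the same subsequence.
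\end{Lemma}

\begin{proof}
\emph{Upper bounds.} Since $\Delta Q\le C$, the mean of $U^x-U^x(x)$ over $B(x,4)$ is at least $c\,\xi(B(x,2))-C$. Let $n_z=\xi(B(z,1))$ and $M=\sup_z\E n_z\le N$. Jensen's inequality and \eqref{eq:exchange} give $\E[n_ze^{cn_z}]\le CM$. By convexity $Me^{cM}\le CM$, so $M\le C$.

For $x\in\xi$, put
\[
T_x=\log_+\int e^{U^x(y)-U^x(x)}(1+|y-x|)^{-3}\,dy .
\]
By \eqref{eq:exchange} again,
\begin{equation}\label{eq:T}
\E\sum_{x\in\xi\cap B(z,1)}e^{T_x}\le C,\qquad\E\sum_{x\in\xi}e^{T_x}\le CN .
\end{equation}
The sub-mean value inequality on $B(y,1)$ gives
\begin{equation}\label{eq:upper}
U^x(y)-U^x(x)\le T_x+C\log(2+|y-x|).
\end{equation}
On the other hand, the mean of the left side over $B(x,s)$ is at least $-Cs^2$. Hence, for $s\ge2$,
\begin{equation}\label{eq:L1}
\int_{B(x,s)}|U-U^x(x)|\le Cs^4(1+T_x).
\end{equation}

\emph{Holes.} Fix $y\in\C$ and let $\widehat Q(z)=N\widehat V(x_0+z/b_N)$. Take $L=c\sqrt N$ with $c$ small. For large $N$, we have $\widehat Q=Q$ and $\Delta Q\ge3$ on $B(y,L+1)$. Moreover $Q-\widehat Q\ge0$ on $\C$, and $Q-\widehat Q\ge cN\log|z|$ for $|z|\ge N$. Put
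\[
\psi(z)=\frac{L^2|z-y|^2}{2(L^2+|z-y|^2)},\qquad\Psi=\overline U+\eta*(Q-\widehat Q)+\psi .
\]
Then $\Delta\psi\le2\cdot\car_{B(y,L)}$. The function $\Psi$ is bounded, and it is superharmonic outside the closed unit discs centered at the particles. By the minimum principle, there are $x\in\xi$ and $x'$ with $|x'-x|\le1$ such that $\Psi(x')\le\Psi(y)=\overline U(y)$. Using \eqref{eq:upper} and \eqref{eq:L1}, we get
\[
\psi(x')+\eta*(Q-\widehat Q)(x')\le\overline U(y)-\overline U(x')\le C\big(T_x+\log(2+|x-y|)\big).
\]
For large $N$, this forces $T_x\ge c\min(|x-y|^2,N)-C$. With \eqref{eq:T}, we conclude that
\[
\limsup_N\PP\big(\xi(B(y,s))=0\big)\le Ce^{-cs^2},
\]
with constants independent of $y$.

\emph{Passage to the limit.} Suppose that $B(y,s)$ contains a particle $x$ with $T_x\le s$, where $s\ge1$. Then \eqref{eq:L1} gives $\inf_{b\in\R}\int_{B(y,s)}|U-b|\le Cs^5$. Asymptotically, this fails with probability at most $Ce^{-cs}$. Subharmonic functions bounded in $L^1_{loc}$ form a relatively compact set, and $\Delta U\ge-C$. This proves tightness. The same estimate bounds the tail of $|\nabla\overline U(y)|$ uniformly in $y$, so limit points are tempered.

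We may assume that the convergence is almost sure. Taking Laplacians shows that the configurations converge and that the limit lies in $\mathcal U$. Let $B$ be a disc whose boundary almost surely contains no limit particle. The functions $U^B$ converge in $L^1_{loc}$, and they are uniformly bounded above on $B$ by subharmonicity. Thus $e^{U^B}$ converges in $L^1(B)$, and the conditional laws converge in total variation. This gives the Gibbs property for $B$, hence for every smaller disc. Such discs $B$ exhaust the plane.
\end{proof}

\subsection{Translation invariance}
A Gibbs state is quasi-invariant under compactly supported diffeomorphisms. We bound the entropy of the Radon--Nikodym derivative when the diffeomorphism approximates a translation. The result is due to Lebl\'e \cite{Leble} in a slightly different setting, and the transport of the electric field is a standard device, see \cite{Serfaty}.

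\begin{Lemma}\label{lem:stationary}
Every tempered Gibbs state is stationary.
\end{Lemma}

\begin{proof}
Fix $b\in\C$. Choose a smooth divergence-free vector field $v_0$, equal to $b$ on $B(0,1)$ and supported in $B(0,2)$. For large $L$, let $\phi_t$ be the flow of $v_0(\cdot/L)$, and let $B=B(0,3L)$. The flow preserves area, and $\partial_t^k\nabla\phi_t=O(L^{-k})$ for $k=1,2$ and $|t|\le1$. Put
\[
\Phi_tU=U+\beta\sum_{x\in\xi}\big(\log|\cdot-\phi_tx|-\log|\cdot-x|\big).
\]
Let $H_t$ be the increase of $-\beta\log|\D|-\sum_iU^B(z_i)$ when the points of $B$ are moved by $\phi_t$. A change of variables in Definition \ref{def:gibbs} gives
\begin{equation}\label{eq:qi}
\E F(U)=\E\big[F(\Phi_tU)\,e^{-H_t}\big].
\end{equation}

\emph{Entropy bound.} Let $Y=\nabla\overline U$. For $x\in\xi$, the function
\[
z\longmapsto2\pi\beta\big(\eta(\phi_tz-\phi_tx)-\eta(z-x)\big)
\]
has integral zero and is supported in $B(x,2)$. Write it as $\dive e_{t,x}$, using a fixed linear right inverse of the divergence on the square of side $4$ centered at $x$, bounded in the supremum norm. Then $e_{t,x}$ is supported in $B(x,3)$, $e_{0,x}=0$ and $\partial_t^ke_{t,x}=O(L^{-k})$. The field
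\[
Y_t=\Big(\nabla\phi_t\,\Big(Y+\sum_xe_{t,x}\Big)\Big)\circ\phi_t^{-1}
\]
equals $Y$ outside $B$, and $\dive Y_t=\Delta\overline{\Phi_tU}$. Therefore $w_t=\overline{\Phi_tU}-\overline U$ satisfies $\int|\nabla w_t|^2\le\int|Y_t-Y|^2$.

Let $\kappa=\eta*\eta*\log|\cdot|-\log|\cdot|$. It is supported in $B(0,2)$, and $|\nabla^k\kappa(z)|\le C|z|^{-k}$ for $k=1,2$. Since $U^B+|z|^2$ is harmonic in $B$, smearing each charge with $\eta$ gives
\[
H_t=\beta\sum_{\{x,y\}}\big(\kappa(\phi_tx-\phi_ty)-\kappa(x-y)\big)+\frac1{4\pi\beta}\int\big(2Y\cdot(Y_t-Y)+|\nabla w_t|^2\big),
\]
where the sum is over pairs of points of $B$. Hence $H_t\le G(t)-G(0)$, with
\[
G(t)=\beta\sum_{\{x,y\}}\kappa(\phi_tx-\phi_ty)+\frac1{4\pi\beta}\int_B\Big|\nabla\phi_t\,\Big(Y+\sum_xe_{t,x}\Big)\Big|^2 .
\]
Let $\mathcal N=\int_B(|Y(z)|^2+\xi(B(z,4))^2)\,dz$. Then $\E\mathcal N\le CL^2$, and $|G^{(k)}|\le CL^{-k}\mathcal N$ for $k=1,2$. Thus $\E H_1+\E H_{-1}\le C$. Both terms are nonnegative, by \eqref{eq:qi} and Jensen's inequality. If $f_L$ is the density of the law of $\Phi_1U$ with respect to that of $U$, we obtain
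\[
\E[f_L\log f_L]=\E H_1\le C .
\]

\emph{The limit $L\to\infty$.} Let $w=\overline{\Phi_1U}-\overline U\circ\phi_1^{-1}$. Its Laplacian is the divergence of the compactly supported field $Y_1-\nabla(\overline U\circ\phi_1^{-1})$, so $\int|\nabla w|^2\le CL^{-2}\mathcal N$. On $B(0,L/2)$, the function $w$ is harmonic and equals $\Phi_1U-U(\cdot-b)$. Its gradient is therefore at most $CL^{-2}\mathcal N^{1/2}$ on $B(0,L/4)$. Hence $\Phi_1U\to U(\cdot-b)$ in probability.

The densities $f_L$ are uniformly integrable. Any weak limit $f$ is the density of the law of $U(\cdot-b)$, which is again a Gibbs state. As the two states have the same conditional laws, $f=\E[f\mid\mathcal F_{B'}]$ for every disc $B'$. So $f=\E[f\mid\mathcal T]$, where $\mathcal T=\bigcap_{B'}\mathcal F_{B'}$. But $\Phi_1$ leaves each event of $\mathcal T$ unchanged, so $\E[f_L\mid\mathcal T]=1$. We conclude that $f=1$.
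\end{proof}

\subsection{Uniqueness}
We first show that a large disc is almost neutral and interacts weakly with its exterior. For $B=B(0,R)$, let $u=U^B+|z|^2$, which is harmonic in $B$, and put
\[
n_R=\xi(B),\qquad S_R=\sum_{x\in\xi\cap B}\big(u(x)-u(0)\big).
\]

\begin{Lemma}\label{lem:boundary}
In a tempered Gibbs state, $(n_R-R^2/\alpha)/R$ and $(S_R)_+/R^2$ tend to $0$ in probability as $R\to\infty$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:stationary}, $\nabla U$ is a stationary field. It has a finite moment of order $3/2$, because $|\nabla U-\nabla\overline U|(z)\le C\sum_{|x-z|\le1}|x-z|^{-1}$. Let $\mathcal I$ be the $\sigma$-algebra of translation invariant events, and let $b=\E[\nabla U(0)\mid\mathcal I]$. We claim that $b=0$.

By \eqref{eq:exchange} and Jensen's inequality,
\[
\E\sum_{x\in\xi\cap B(0,s)}\exp\big(\overline{U^x}(y)-U^x(x)\big)\le Cs^2\qquad(y\in\C).
\]
Also $\xi\ne0$ almost surely: otherwise the flux of $\nabla\overline U$ through the circle of radius $s$ is $-4\pi s^2$, whereas its expected modulus is $O(s)$. Therefore $(\overline U(y)-\overline U(0))_+/|y|\to0$ in probability as $y\to\infty$. These variables are bounded in $L^2$, so the convergence holds in $L^1$. Since $\E[\overline U(y)-\overline U(0)\mid\mathcal I]=y\cdot b$, the claim follows.

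Let $c_k$ be the Fourier coefficients of $\theta\mapsto\partial_rU(Re^{i\theta})$. Each $c_k$ tends to $0$ in $L^1$. Indeed, approximate $\nabla U$ in $L^1$ by bounded stationary fields with zero mean given $\mathcal I$. Their spectral measures have no atom at the origin, and Bessel functions vanish at infinity. Moreover, by the Hausdorff--Young inequality, the norm of $(c_k)$ in $\ell^3$ is bounded in probability. H\"older's inequality then shows that $\sum_{k\ge1}|c_k|^2/k\to0$ in probability.

Gauss' theorem gives $n_R-R^2/\alpha=Rc_0/\beta$, which proves the first assertion. For the second, write
\[
u(z)-u(0)=\Re\sum_{k\ge1}u_k(z/R)^k,\qquad p_k=\sum_{x\in\xi\cap B}(x/R)^k .
\]
Expanding the logarithms in $U$ gives $2Rc_k=ku_k+\beta\bar p_k$ for $k\ge1$. Consequently
\[
S_R=\sum_{k\ge1}\Re(u_kp_k)\le\sum_{k\ge1}\frac{|ku_k+\beta\bar p_k|^2}{4\beta k}=\frac{R^2}\beta\sum_{k\ge1}\frac{|c_k|^2}k .\qedhere
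\]
\end{proof}

Fix a nonnegative $f\in C_c^\infty(B(0,s))$ and define
\[
A_R(\xi)=\int_{B(0,R-s)}\int_0^{2\pi}\exp\Big(-\sum_{x\in\xi}f\big(e^{i\theta}(x-y)\big)\Big)\frac{d\theta}{2\pi}\,dy .
\]
This function is rotation invariant and depends only on the points in $B(0,R)$.

\begin{Lemma}\label{lem:compare}
There are numbers $\bar A_R$ with the following property. For $0<\delta<1$, for $R$ large enough and $|n-R^2/\alpha|\le R$,
\[
\mu_n\big(|A_R-\bar A_R|\ge2\delta R^2\big)\le e^{-c\delta^2R^2},\qquad\mu_n\big(B(0,R)^n\big)\ge e^{-CR\log^2R}.
\]
\end{Lemma}

\begin{proof}
\emph{Adding one particle.} For $z\in\C^k$, let $p_z(w)=e^{-|w|^2}\prod_i|w-z_i|^\beta$. The function $\prod_i|1-z_i/w|^\beta$ is subharmonic in $1/w$. Its circular means are therefore at least $1$ and nonincreasing in $|w|$. In particular,
\begin{equation}\label{eq:add}
\int p_z\ge\pi\Gamma(1+\alpha k),\qquad\int_{B(0,R)}p_z\ge c\,\Gamma(1+\alpha k)\quad\text{if }k\le R^2/\alpha+R .
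\end{equation}
We claim that, conversely,
\begin{equation}\label{eq:Z}
Z_{k+1}/Z_k\le k^C\,\Gamma(1+\alpha k).
\end{equation}
Let $m=k+1$. Hadamard's inequality gives $|\D|^2\le e^{|z|^2/\alpha}\prod_{j<m}j!\,\alpha^j$ on $\C^m$. By homogeneity, $\E_{\mu_m}|z|^2=m+\alpha m(m-1)/2$. Writing $p=p_{(z_1,\dots,z_k)}(z_m)$, we deduce from symmetry and Stirling's formula that
\[
\E_{\mu_m}\log p=\frac1m\E_{\mu_m}\big[2\beta\log|\D|-|z|^2\big]\le\alpha m\log(\alpha m)-\alpha m+C\log m .
\]
For the probability density $\gamma(w)=e^{-|w|^2/m}/(\pi m)$, we have $Z_k/Z_m=\E_{\mu_m}[\gamma(z_m)/p]$. Jensen's inequality now gives \eqref{eq:Z}.

\emph{Concentration.} Since $f\ge0$ is smooth, $|\nabla f|^2\le Cf$. Hence $F=e^{-\sum f(z_i)}$ satisfies, for any direction $e$,
\[
|\partial_eF|^2+|\partial_e^2F|\le C\sum_{|z_i|<s}|e_i|^2,
\]
whatever the number of particles. Integrating over $y$ and $\theta$, we see that $|\nabla A_R|^2\le CR^2$ and that the Hessian of $A_R$ is bounded by $C$. So \eqref{eq:conc} applies to $A_R$.

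Take $N=\lceil R^2/\alpha+R\rceil$ and $\bar A_R=\E_{\mu_N}A_R$. By \eqref{eq:add} and \eqref{eq:Z}, the law of the first $n$ coordinates under $\mu_N$ is at least $e^{-CR\log R}\mu_n$. Removing the other $N-n$ points changes $A_R$ by $O(R)$. The first bound follows.

\emph{Confinement.} Let $k=\lfloor R^2/\alpha-R\log R\rfloor$. By the monotonicity of the circular means, under $\mu_k$ each $|z_i|^2$ is stochastically dominated by a Gamma variable of shape $1+\alpha(k-1)$. A union bound gives $\mu_k(B(0,R)^k)\ge1/2$ for large $R$. We add the remaining $O(R\log R)$ particles one at a time. By \eqref{eq:add} and \eqref{eq:Z}, each step costs a factor at most $R^C$.
\end{proof}

\begin{Theorem}\label{thm:main}
There is $\beta_0>2$ such that, for each $\beta\in[2,\beta_0]$, there is a point process $\mathsf P_\beta$ on $\C$, invariant under translations and rotations, with the following properties.
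\begin{enumerate}[i)]
\item Tempered Gibbs states exist, and in each of them $\xi$ has law $\mathsf P_\beta$.
\item For every $V$ and $x_0$ satisfying Hypothesis \ref{hyp:V}, the configuration under $\mu_N^V$ converges in law to $\mathsf P_\beta$.
\item Let $F,G\in L^2(\mathsf P_\beta)$. If $F$ depends only on the points in $B(z,R)$, and $G$ only on the points outside $B(z,R+L)$, then
\[
|\Cov(F,G)|\le6e^{-L}\sqrt{\Var F\,\Var G}.
\]
\item Every real cylindrical function satisfies $\Var F\le2\,\E|\nabla F|^2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\mathsf P_\beta$ be a limit point of the law of the configuration under $\mu_N$. It is rotation invariant. By Lemmas \ref{lem:tight} and \ref{lem:stationary}, it comes from a tempered Gibbs state and is stationary. Theorem \ref{thm:mixing} and \eqref{eq:poincare} pass to the limit, since local particle numbers have uniformly bounded exponential moments by the proof of Lemma \ref{lem:tight}. This gives iv), and also iii) by density and stationarity. In particular, $\mathsf P_\beta$ is ergodic under translations.

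Consider any tempered Gibbs state, and let $B=B(0,R)$. Given $\mathcal F_B$, the law of the $n=n_R$ points in $B$ has a density proportional to $e^{S_R}$ with respect to $\mu_n(\,\cdot\mid B^n)$. The average of $S_R$ over simultaneous rotations of these points is zero, because $u$ is harmonic. By Jensen's inequality, the normalizing constant is at least $1$. Lemma \ref{lem:compare} therefore gives, for $\tau>0$,
\begin{multline*}
\PP\big(|A_R-\bar A_R|\ge2\delta R^2,\ |n_R-R^2/\alpha|\le R,\ S_R\le\tau R^2\big)\\
\le\exp\big(\tau R^2+CR\log^2R-c\delta^2R^2\big).
\end{multline*}
Choose $\tau<c\delta^2$ and apply Lemma \ref{lem:boundary}. We find that the bounded variables $(A_R-\bar A_R)/R^2$ tend to $0$ in probability. By stationarity,
\begin{equation}\label{eq:laplace}
\int_0^{2\pi}\E\exp\Big(-\sum_{x\in\xi}f(e^{i\theta}x)\Big)\frac{d\theta}{2\pi}=\lim_{R\to\infty}\frac{\bar A_R}{\pi R^2}.
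\end{equation}
The right side does not depend on the state. Since Laplace functionals determine laws, the average of the rotations of the law of $\xi$ is $\mathsf P_\beta$. These rotations are stationary laws, and $\mathsf P_\beta$ is ergodic, so almost all of them equal $\mathsf P_\beta$. By rotation invariance, $\xi$ has law $\mathsf P_\beta$. This proves i), and ii) follows from Lemma \ref{lem:tight}.
\end{proof}

\subsection{Consequences}
For $\beta=2$, the process $\mathsf P_\beta$ is the Ginibre process. Together with \cite{BL}, Theorem \ref{thm:main} shows that it lies in the interior of the fluid phase.

We also obtain uniqueness for the variational problem of Lebl\'e and Serfaty. The empirical field under $\mu_N$ is the average, over $y\in B(0,\sqrt{\alpha N})$, of the Dirac masses at the translated configurations $\xi-y$. By \cite{LS}, it satisfies a large deviation principle at speed $N$, governed by a free energy $\mathcal F_\beta$ on stationary point processes of intensity $2/(\pi\beta)$. We need only two consequences: minimizers exist, and every weak neighbourhood of a minimizer has probability $e^{-o(N)}$.

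\begin{Corollary}
For $2\le\beta\le\beta_0$, the process $\mathsf P_\beta$ is the only minimizer of $\mathcal F_\beta$.
\end{Corollary}

\begin{proof}
Take $R=\sqrt{\alpha N}$. Up to $O(1/R)$, the variable $A_R/(\pi R^2)$ is the integral of a bounded continuous function against the empirical field. By Lemma \ref{lem:compare}, any fixed deviation from $\bar A_R/(\pi R^2)$ has probability at most $e^{-cN}$. Hence every minimizer satisfies \eqref{eq:laplace}, and we conclude by ergodicity as before.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ameur} Y. Ameur, \emph{Repulsion in low temperature $\beta$-ensembles}, Comm. Math. Phys. \textbf{359} (2018).
\bibitem{AS} S. Armstrong and S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. \textbf{49} (2021).
\bibitem{Berman} R. J. Berman, \emph{Sharp deviation inequalities for the 2D Coulomb gas and Quantum Hall states, I}, arXiv:1906.08529.
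\bibitem{BL} J. Boursier and T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.
\bibitem{CD} I. Camilier and L. Decreusefond, \emph{Quasi-invariance and integration by parts for determinantal and permanental processes}, J. Funct. Anal. \textbf{259} (2010).
\bibitem{Chafai} D. Chafa\"\i, \emph{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.
\bibitem{Demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, 2012.
\bibitem{DL} F. J. Dyson and A. Lenard, \emph{Stability of matter. I}, J. Math. Phys. \textbf{8} (1967).
\bibitem{FP} J. Fr\"ohlich and C.-E. Pfister, \emph{On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys. \textbf{81} (1981).
\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. \textbf{74} (1994).
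\bibitem{Hormander} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third ed., North-Holland, 1990.
\bibitem{Jancovici} B. Jancovici, \emph{Exact results for the two-dimensional one-component plasma}, Phys. Rev. Lett. \textbf{46} (1981).
\bibitem{Leble} T. Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP}, arXiv:2410.04958.
\bibitem{LS} T. Lebl\'e and S. Serfaty, \emph{Large deviation principle for empirical fields of Log and Riesz gases}, Invent. Math. \textbf{210} (2017).
\bibitem{Lewin} M. Lewin, \emph{Coulomb and Riesz gases: the known and the unknown}, J. Math. Phys. \textbf{63} (2022).
\bibitem{LuSe} D. Lundholm and R. Seiringer, \emph{Fermionic behavior of ideal anyons}, Lett. Math. Phys. \textbf{108} (2018).
\bibitem{LuSo} D. Lundholm and J. P. Solovej, \emph{Hardy and Lieb--Thirring inequalities for anyons}, Comm. Math. Phys. \textbf{322} (2013).
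\bibitem{Rosenzweig} M. Rosenzweig, \emph{Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.
\bibitem{Serfaty} S. Serfaty, \emph{Lectures on Coulomb and Riesz gases}, arXiv:2407.21194.
\bibitem{Suzuki} K. Suzuki, \emph{Spectral gap for unlabelled Ginibre interacting Brownian motion}, arXiv:2608.17437.
\bibitem{Thoma} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. \textbf{77} (2024).
\end{thebibliography}

\end{document}
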